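\documentclass{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem*{mteor}{Main Theorem}
\newtheorem*{mcor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\def\C{\mathbb{C}}
\def\Ch{\widehat{\mathbb{C}}}
\def\D{\mathbb{D}}
\def\Z{\mathbb{Z}}
\def\Sone{\mathbb{S}^1}
\def\M{\mathcal{M}}
\def\Y{\mathcal{Y}}
\def\ov{\overline}

\begin{document}
\title{Matings with Fuchsian and reflection groups:\\ The connectedness loci are connected}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the connectedness locus of the conformal matings with a given parabolic external map is connected, in every degree. The theorem applies to matings with Hecke groups and with the other genus zero orbifold groups which carry factor Bowen--Series maps, to Schwarz reflections modelled on ideal polygon groups, and to parabolic rational maps.

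To join two matings we convert their cusps into attracting petals by quasiconformal surgery, open the petals, travel through a space of polynomials, and close the petals again.
\end{abstract}

\section{Introduction}\label{intro}
A connectedness locus is defined by a property of each of its members, and there is no formal reason for it to be connected itself. Douady and Hubbard \cite{DH1} proved that the Mandelbrot set is connected. The corresponding theorem is due to Branner and Hubbard \cite{BH} for cubic polynomials, and to Lavaurs \cite{Lav} in arbitrary degree (see also \cite{DP}). We consider the same question for the matings between maps and groups which originate in the work of Bullett and Penrose \cite{BP}.

In the general theory of such matings, developed by Mj and Mukherjee \cite{MM} and by Luo, Lyubich and Mukherjee \cite{LLM}, the group is represented by an {\it external map} $E$. This is defined on $\ov\D\setminus\Delta$, where $\Delta\ni0$ is an open ideal polygon, and it restricts to a $d$-fold covering of the circle. We call $f$ a {\it mating with external map $E$} if there is a conformal embedding $\psi:\D\to\Ch$, continuous on $\ov\Delta$, such that:
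\begin{enumerate}
\item $f$ is continuous on $\Ch\setminus\psi(\Delta)$ and meromorphic in the interior of this set, and
\item $f\circ\psi=\psi\circ E$ on $\D\setminus\Delta$, and $f$ maps the continuum $K=\Ch\setminus\psi(\D)$ into itself.
\end{enumerate}
After a M\"obius conjugacy we have $\psi(z)=1/z+O(z)$. The {\it connectedness locus} $\M(E)$ is the set of these normalised matings, with the topology of locally uniform convergence of $\psi$.

For one-parameter families the topology of $\M(E)$ can be reached by planar methods. Milnor uniformised the complement of the parabolic Mandelbrot set \cite{M}, and Petersen and Roesch \cite{PR} proved that this set is homeomorphic to the Mandelbrot set. Bullett and Lomonaco \cite{BL} proved that it is also homeomorphic to the connectedness locus for the modular group, by a surgery which exchanges one parabolic external map for another uniformly in the parameter.

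Neither approach is available in higher degree. The loci are no longer planar, and straightening maps are in general discontinuous \cite{DH2,I}. Bullett, Lomonaco, Lyubich and Mukherjee \cite{BLLM} proved that the parabolic connectedness locus of degree $d$ is compact, and that each of its members can be mated with a Hecke group. In \cite{LLM} certain parts of $\M(E)$ are identified with the corresponding parts of a polynomial connectedness locus: the geometrically finite maps, and the periodically repelling, finitely renormalisable ones. But it is also shown there that this identification can be discontinuous in both directions, so connectedness cannot be inherited through it. To our knowledge the question has remained open for all these families when $d\ge3$. We answer it for the class of {\it parabolic external maps} of Definition \ref{ext}, which includes all the examples just mentioned.

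\begin{mteor}
For every parabolic external map $E$, of any degree $d\ge2$, the connectedness locus $\M(E)$ is compact and connected.
\end{mteor}

No assumption is made on the critical orbits or on the neutral cycles of the maps in $\M(E)$. In particular we do not need to know that $f|_K$ is conjugate to a polynomial.

Following \cite{BLLM}, let $\mathcal B_d$ be the set of rational maps of degree $d$ having a parabolic fixed point of multiplier $1$ with a completely invariant, simply connected immediate basin which contains a single critical point.

\begin{mcor}
The following spaces are connected:

(i) the parabolic connectedness locus $\mathcal B_d/PSL(2,\C)$, for every $d\ge2$;

(ii) the connectedness locus of the matings with any factor Bowen--Series map, in particular with the Farey map of any Hecke group;

(iii) the connectedness locus of the Schwarz reflections whose external map is the Nielsen map of a given ideal polygon group, or an anti-Farey map.
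\end{mcor}

The polynomial loci have the stronger property of being cell-like \cite{BH,Lav,DP}. We do not prove this for $\M(E)$.\\

\noindent\textbf{The anti-holomorphic case.}
In (iii) the maps $E$ and $f$ reverse orientation. One-parameter families of this kind were studied by Lee, Lyubich, Makarov and Mukherjee \cite{LLMM}. Our proof covers both cases at once, with the following convention. When $E$ reverses orientation, the words `conformal', `holomorphic', `meromorphic' and `polynomial', {\it applied to a map which is being iterated}, carry the prefix `anti'. Conjugacies always preserve orientation. We write $m_d(z)=z^d$ or $m_d(z)=\bar z^d$, according to the case.\\

\noindent\textbf{Strategy of proof and layout of paper.}
In Section \ref{families} we define parabolic external maps. They come in two kinds: those with {\it cusps}, which arise from groups, and those with {\it petals}, which are analytic on the whole circle. A mating of the second kind is holomorphic on a full neighbourhood of $K$, and so its limits are controlled by the maximum principle.

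Section \ref{surgery} contains the surgery. To pass from cusps to petals we use the idea of \cite{BL}, which goes back to Lomonaco's parabolic-like maps \cite{L} (see also \cite{LPS,BLLM}): keep the dynamics on the two repelling sides of each parabolic point, and use Fatou coordinates to replace what lies between them. We cannot expect a continuous map between parameter spaces. Instead we retain {\it all} the straightening maps with a given bound on their dilatation, and these form a compact connected set (Lemma \ref{transfer}). We then open the petals of a mating by a small perturbation, a local form of the plumbing of \cite{GM,CT}, and obtain a polynomial-like map. The essential point is that any two matings can be opened so that their fundamental annuli are almost conformally equivalent, whatever the multiplicities of their parabolic points (Lemma \ref{compare}).

In Section \ref{conn} we straighten these two polynomial-like maps, and join the resulting polynomials by a path along which the critical points escape slowly, if at all. The existence of the path is proved in the Appendix. We carry the path back by surgery and let the perturbation tend to zero. The limit is a continuum in $\M(E)$ which contains both matings. The Corollary is deduced in Section \ref{cor}.

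\section{The families $\M(E)$ and $\mathcal P(a)$}\label{families}
\subsection{Parabolic external maps}\label{examples}
Let $\Pi\subset\Pi'\subset\D$ be Jordan domains containing $0$, whose boundaries are piecewise smooth inside $\D$, with no zero angles. Suppose that the set $Z=\partial\Pi\cap\Sone$ of {\it tips} is finite and non-empty, and that $\ov\Pi\subset\Pi'\cup Z$.

\begin{defi}\label{ext}
A {\it parabolic external map} of degree $d$ is a $d$-fold covering
$$E:\ov\D\setminus\Pi'\to\ov\D\setminus\Pi$$
which restricts to a $d$-fold covering of $\Sone$, permutes $Z$, and has the following properties.
\begin{enumerate}
\item $E$ extends conformally to a neighbourhood of each point of its domain outside $Z$.
\item The orbit of every point of $\D\setminus\Pi'$ eventually enters $\Pi'$.
\item Either all the tips are cusps or all are petals, in the following sense.

{\it Cusps.} For each tip $t$, and each of its two sides on $\Sone$, there is a conformal or anti-conformal chart $\zeta$ from a neighbourhood of $t$ in $\ov\D$ onto a neighbourhood of $\infty$ in the closed upper half-plane. In this chart the part of $\ov\D\setminus\Pi$ on the given side is $\{0\le\arg\zeta\le\pi/4\}$, and $E$, read from one chart to the next, is $\zeta\mapsto\zeta-1$.

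{\it Petals.} $E$ extends conformally to a neighbourhood of each tip $t$. There is a conformal chart $w$ from a subdomain of $\D\setminus\{0\}$ onto a sector $\{|\arg w|<5\pi/6,\ |w|>R_0\}$, with $t$ corresponding to $\infty$. Near $t$ the domain $\Pi$ is $\{|\arg w|<3\pi/4\}$, and $E$, read from one chart to the next, is $w\mapsto w+1$ (or $w\mapsto\bar w+1$ in the anti-holomorphic case).
\end{enumerate}
\end{defi}

We put $Z'=E^{-1}(Z)=\partial\Pi'\cap\Sone$. In a petal chart we write
$$\Lambda_R=\{|\arg w|\le4\pi/5,\ |w|\ge R\}.$$

The basic example with petals is the Blaschke product
$$B_d(z)=\frac{(d+1)z^d+(d-1)}{(d-1)z^d+(d+1)}.$$
Let $\phi$ be its Fatou coordinate on $\D$, with $\phi(0)=0$. The inverse branch of $\phi$ which maps a right half-plane onto an attracting petal extends univalently to $\C\setminus(-\infty,0]$. Put $w=\phi-1/2$, let $\Pi$ correspond to $\{|\arg w|<3\pi/4\}$ under this branch, and let $\Pi'=B_d^{-1}(\Pi)$. As $\Pi$ contains the critical value, the definition is satisfied once we have moved a point of $\Pi$ to $0$ by an automorphism of $\D$.

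The examples with cusps are the factor Bowen--Series maps (among them the Farey maps), the Nielsen maps and the anti-Farey maps. We refer to \cite{MM,LLM,BLLM} for their construction, and recall the features that we use. Each is defined outside an ideal polygon $\Delta$ in $\D$, or in the quotient of $\D$ by a finite rotation group. It is a $d$-fold covering over $\ov\D\setminus\Delta$, and every orbit in $\D$ reaches $\ov\Delta$. It permutes the sides and the vertices of $\Delta$, and sends the points just outside a side into $\Delta$. Its only break points are the vertices, and on either side of a vertex an iterate is induced by a parabolic element of the group.

Linearising these parabolic elements gives charts in which $E$ is $\zeta\mapsto\zeta-1$ and the adjacent side of $\Delta$ is a vertical line $\mathrm{Re}\,\zeta=b$. Add the same large constant to all the charts, so that each $b$ is large. Let $\Pi$ be the union of $\Delta$ with the wedges $\{b\le\mathrm{Re}\,\zeta<\mathrm{Im}\,\zeta\}$, and let $\Pi'=(\ov\Delta\cap\D)\cup E^{-1}(\Pi)$. The closure in $\D$ of each wedge is mapped into $\Pi$, except for its vertical side, which lies in $\ov\Delta$. Hence $\ov\Pi\subset\Pi'\cup Z$, and the definition is satisfied.

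\subsection{The family $\M(E)$}
We call a conformal embedding {\it normalised} if it has the form $1/z+O(z)$ at $0$. The normalised embeddings $\psi:\D\to\Ch$ form a compact space $\Sigma$. We write $K_\psi=\Ch\setminus\psi(\D)$. The {\it inside} of a Jordan curve in $\C$ is the bounded component of its complement.

\begin{defi}\label{locus}
$\M(E)$ is the set of $\psi\in\Sigma$ such that $\psi|_{\Pi'}$ extends continuously to $\ov{\Pi'}$, and $\psi\circ E\circ\psi^{-1}$ extends to a continuous map $f_\psi:\Ch\setminus\psi(\Pi')\to\C$ which is holomorphic on $\Ch\setminus\psi(\ov{\Pi'})$.
\end{defi}

We check in Section \ref{cor} that for groups this agrees with the description in the Introduction. Observe that
\begin{equation}\label{inv}
f_\psi(K_\psi)\subset K_\psi.
\end{equation}
Indeed $f_\psi(\partial K_\psi)\subset K_\psi$ by continuity. By the open mapping theorem, $f_\psi(K_\psi)\setminus K_\psi$ is therefore both open and closed in $\psi(\D)$. It does not contain $\infty$, so it is empty.

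Suppose now that $E$ has petals. Then $E$ extends across the whole of $\partial\Pi'$. We fix smooth Jordan curves $\gamma\subset\Pi$ and $\gamma'\subset\Pi'$ around $0$, close to the respective boundaries, such that
$$E:\ov{A'}\to\ov A$$
is a $d$-fold covering, holomorphic on a neighbourhood of $\ov{A'}$. Here $A$ and $A'$ are the open annuli between $\Sone$ and $\gamma$, $\gamma'$ respectively, and $E^{-1}(\Pi\cap A)=\Pi'\cap A'$.

\begin{lemma}\label{petal}
Suppose that $E$ has petals.

(i) A map $\psi\in\Sigma$ lies in $\M(E)$ if and only if $\psi\circ E\circ\psi^{-1}$ extends holomorphically from $\psi(A')$ to the whole inside of $\psi(\gamma')$.

(ii) $\M(E)$ is compact. The extension $f_\psi$ depends continuously on $\psi\in\M(E)$, and so does $\psi|_{\ov{\Pi'}}$ in the uniform topology.

(iii) Let $\psi\in\M(E)$ and $t\in Z$. Then $x=\psi(t)$ is a parabolic periodic point of $f_\psi$. If $\nu(x)$ is its number of attracting directions, then in the chart at $t$,
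$$\frac{d}{dw}\log(\psi(w)-x)=-\frac{1+o(1)}{\nu(x)\,w}\qquad\text{as }w\to\infty.$$
\end{lemma}

\begin{proof}
Let $\M^*$ be the set of $\psi$ with the extension property in (i). We have $\M(E)\subset\M^*$, since the finitely many points $\psi(Z')$ are removable singularities. If $\psi_j\in\M^*$ and $\psi_j\to\psi$, then the extensions converge uniformly near $\psi(\gamma')$, and hence on its inside, by the maximum principle. So $\M^*$ is compact and the extension depends continuously on $\psi$. The proof of (\ref{inv}) applies to $\M^*$.

Let $m$ be an even multiple of the periods of all the tips, so that $E^m$ is $w\mapsto w+m$ in each chart. Koebe's theorems, applied on a disc about $w$ of radius comparable to $|w|$, give
\begin{equation}\label{step}
|f_\psi^m(\psi(w))-\psi(w)|\le\frac{C}{|w|}\,\mathrm{dist}(\psi(w),K_\psi)\qquad(w\in\Lambda_R),
\end{equation}
where $R$ is large and $C$ and $R$ are independent of $\psi\in\M^*$.

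Let $\psi_j\to\psi$ in $\M^*$ and $R_j\to\infty$. Any Hausdorff limit of the closures of the sets $\psi_j(\Lambda_{R_j})$ is a continuum in $K_\psi$, and by (\ref{step}) it consists of fixed points of $f_\psi^m$. There are only finitely many of these in $K_\psi$, so the limit is a point. Taking $\psi_j=\psi$ shows that $\psi(w)$ has a limit $x$ as $w\to\infty$ in $\Lambda_R$. For a general sequence, take $R_j\to\infty$ so slowly that $\psi_j-\psi\to0$ uniformly on $\Lambda_R\cap\{|w|\le R_j\}$. The limit point is then $x$, and we conclude that $\psi_j\to\psi$ uniformly on $\Lambda_R$. The same argument applies to the end of $\Pi'$ at a point of $Z'\setminus Z$, since there the limit continuum lies in a fibre of $f_\psi$. This proves (i) and (ii).

By (\ref{step}), $|f_\psi^m(z)-z|=o(|z-x|)$ along $\psi(\Lambda_R)$, so $x$ is a fixed point of $f_\psi^m$ with multiplier $1$. The orbits of the points $\psi(w)$, for $w$ in a far right half-plane, converge locally uniformly to $x$ without landing on it. They therefore converge along a single attracting direction. Let $\phi$ be the Fatou coordinate of that direction, scaled so that $\phi\circ f_\psi^m=\phi+m$. As $\psi$ is injective and $\phi$ is injective on a petal, $\phi\circ\psi$ induces an injective holomorphic self-map of the cylinder $\C/m\Z$. It acts as the identity on the fundamental group, so it is a translation. By analytic continuation $\psi(w)=\phi^{-1}(w+\mathrm{const})$ for all large $w$ in the chart. The classical asymptotics give $\phi^{-1}(w)-x\sim\mathrm{const}\cdot w^{-1/\nu(x)}$ in every sector $|\arg w|\le\alpha<\pi$, and Cauchy's estimate yields (iii).
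\end{proof}

\subsection{The family $\mathcal P(a)$}
For a monic centred polynomial $P$ of degree $d$, let $G_P$ be its Green function, and let $M(P)$ be the largest value of $G_P$ at a critical point in $\C$. The inverse B\"ottcher coordinate $\beta_P(z)=z+O(1/z)$ is univalent on $\{\log|z|>M(P)\}$, depends continuously on $P$, and satisfies $P\circ\beta_P=\beta_P\circ m_d$. Put
$$\mathcal P(a)=\{P: M(P)<a\}.$$

\begin{prop}\label{poly}
$\mathcal P(a)$ is path connected for every $a>0$.
\end{prop}

In the holomorphic case this belongs to the theory of \cite{BH,Lav,DP}. The Appendix contains a short proof which is valid in both cases.

\section{The surgery}\label{surgery}
\subsection{Straightening in families}
Douady and Hubbard observed that a limit of straightenings is quasiconformally conjugate to the straightening of the limit \cite{DH2}. The following form of their observation is our substitute for continuity.

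Let $X$ be a compact connected metric space, $\Omega\subset\D$ a domain containing $0$, and $L\ge1$. Suppose that for each $x\in X$ we are given:
\begin{itemize}
\item a quasiconformal embedding $e_x:\Omega\to\Ch$ with $e_x(0)=\infty$, depending continuously on $x$;
\item a nowhere locally constant holomorphic map $f_x$ on an open set $W_x\subset\C$, such that each compact subset of $W_x$ lies in $W_y$ for $y$ near $x$, and $f_y\to f_x$ uniformly on it as $y\to x$.
\end{itemize}
Call $(x,\Phi)$ {\it admissible} if $\Phi$ is an $L$-quasiconformal homeomorphism of $\Ch$, the map $\Phi\circ e_x$ is conformal and normalised, and $\Phi\circ f_x\circ\Phi^{-1}$ is holomorphic on $\Phi(W_x)$.

\begin{lemma}\label{transfer}
If every $x\in X$ belongs to an admissible pair, then the admissible pairs form a compact connected space. Hence so do the maps $\Phi\circ e_x$.
\end{lemma}

\begin{proof}
Fix two distinct points of $\Omega\setminus\{0\}$. Their images under $e_x$, and under the normalised univalent map $\Phi\circ e_x$, are bounded and stay a definite distance apart. As $\Phi(\infty)=\infty$, the maps $\Phi$ lie in a compact family of $L$-quasiconformal homeomorphisms. Admissibility is preserved by uniform limits, so the space is compact.

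Now fix $x$ and consider the Beltrami form $\mu_\Phi$. Admissibility requires that it agree with a prescribed form on $e_x(\Omega)$, that $f_x^*\mu_\Phi=\mu_\Phi$ on $W_x$, and that $\|\mu_\Phi\|_\infty\le(L-1)/(L+1)$. These conditions define a convex set. Each form in it has exactly one integrating map for which $\Phi\circ e_x$ is normalised, and this map varies continuously along a segment of forms \cite{AB}. Thus the projection to $X$ is a closed continuous surjection with connected fibres and connected image. Its domain is therefore connected.
\end{proof}

\subsection{Replacing cusps by petals}
We denote the standard conformal structure by $\mu_0$.

\begin{prop}\label{cusp}
If $E$ has cusps, there is a quasiconformal homeomorphism $u$ of $\ov\D$, fixing $0$, such that $\widehat E=u\circ E\circ u^{-1}$ is a parabolic external map with petals, for the domains $u(\Pi)$ and $u(\Pi')$.
\end{prop}

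\begin{proof}
At a tip $t$ one of the two charts is conformal and the other is anti-conformal. Call them $\zeta^+$ and $\zeta^-$ respectively. By the reflection principle $\zeta^-=-a\ov{\zeta^+}+O(1)$ for some $a>0$. Near $t$ define
$$w=\begin{cases}-\zeta^+&\text{where }0<\arg\zeta^+\le\pi/3,\\ -\ov{\zeta^-}&\text{where }0<\arg\zeta^-\le\pi/3.\end{cases}$$
Both expressions are conformal, and their images are the two halves of the sector $\{2\pi/3\le|\arg w|<\pi\}$. The region left between the two sides is asymptotically a sector of angle $\pi/3$, and $w$ is bi-Lipschitz in $\zeta^+$ along its two edges. Interpolating in polar coordinates, we extend $w$ quasiconformally to this region, with image $\{|\arg w|<2\pi/3\}$ near $\infty$. On its domain near $t$, the map $E$ now reads $w\mapsto w+1$, or $w\mapsto\bar w+1$ if it exchanges the sides. We use the same formula to extend $E$ to a whole neighbourhood of $t$ in $\ov\D$.

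Define a Beltrami form $\mu$ on $\D$ in three stages. On the part of $\Pi'$ in a small neighbourhood of each tip, put $\mu=w^*\mu_0$. Pull this form back by $E$ to the part of $\Pi'$ near each point of $Z'\setminus Z$, and put $\mu=\mu_0$ on the rest of $\Pi'$. Finally, on $\D\setminus\Pi'$, pull back by the first iterate of $E$ which reaches $\Pi'$. All these pullbacks are by conformal maps, so $\|\mu\|_\infty<1$.

The form $\mu$ is standard near each point of $\partial\Pi\cap\D$, and on the inner side of each point of $\partial\Pi'\cap\D$. It is therefore invariant under the extended map $E$ on a neighbourhood of $\ov\D\setminus\Pi'$ in $\ov\D$. Let $u:\ov\D\to\ov\D$ integrate $\mu$ and fix $0$. Then $\widehat E$ is locally conformal on the image of this neighbourhood, and it extends across $\Sone$ by reflection. The boundaries of $u(\Pi)$ and $u(\Pi')$ are piecewise smooth, since $u$ is conformal along $\partial\Pi\cap\D$ and the second boundary is the preimage of the first.

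It remains to check the charts. If $|w|$ is large and $3\pi/4\le|\arg w|<5\pi/6$, then the orbit of $w$ stays near the tips until it enters $\Pi'$, and it does so at a point where $\mu$ is standard. Hence $\mu=w^*\mu_0$ on the far part of $\{|\arg w|<5\pi/6\}$, and $w\circ u^{-1}$ is a petal chart for $\widehat E$.
\end{proof}

\begin{prop}\label{reduce}
If $\M(\widehat E)$ is connected, then $\M(E)$ is compact and connected.
\end{prop}

\begin{proof}
We apply Lemma \ref{transfer} with $X=\M(\widehat E)$, $\Omega=\D$, $L$ the dilatation of $u$, and
$$e_\psi=\psi\circ u,\qquad W_\psi=\Ch\setminus\psi(u(\ov{\Pi'})),$$
the map on $W_\psi$ being $f_\psi$. The compactness and continuity hypotheses hold by Lemma \ref{petal}(ii). Consider the form which equals $(e_\psi)_*\mu_0$ on $\psi(\D)$ and $\mu_0$ on $K_\psi$. It is $f_\psi$-invariant on $W_\psi$, by (\ref{inv}) and because $E$ is locally conformal on $\D\setminus\ov{\Pi'}$. So every $\psi$ belongs to an admissible pair.

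For an admissible pair, $\varphi=\Phi\circ\psi\circ u$ lies in $\M(E)$, with $f_\varphi=\Phi\circ f_\psi\circ\Phi^{-1}$. Conversely let $\varphi\in\M(E)$. The form which equals $\varphi_*\mu$ on $\varphi(\D)$ and $\mu_0$ on $K_\varphi$ is $f_\varphi$-invariant outside $\varphi(\ov{\Pi'})$. Integrate it by a map $\Theta$ for which $\psi=\Theta\circ\varphi\circ u^{-1}$ is normalised. Then $\psi\in\M(\widehat E)$, and $(\psi,\Theta^{-1})$ is an admissible pair which yields $\varphi$. Thus $\M(E)$ is exactly the set of maps $\Phi\circ e_\psi$.
\end{proof}

\subsection{Opening the petals}\label{open}
From now until Section \ref{final} we assume that $E$ has petals. Fix a large $R_1$, and a smooth conformal metric on $\D$ which equals $|dw|$ on $\Lambda_{R_1}$ in every chart. We call it the {\it flat metric}.

For small $\varepsilon>0$, let $Q=Q_\varepsilon$ be the Jordan domain obtained from $\Pi$ by removing $\{|w|\ge3/\varepsilon\}$ at each tip. Let $Q'\subset\Pi'$ be the Jordan domain bounded by $E^{-1}(\partial Q)$. Both are compactly contained in $\D$, and they exhaust $\Pi$ and $\Pi'$ as $\varepsilon\to0$. Note that $Q$ is not contained in $Q'$, since in each chart $Q'=Q-1$. The perturbation is designed to correct this.

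Fix $\psi\in\M(E)$ and an integer $n\ge1$, and write $f=f_\psi$. The map $f$ is proper of degree $d$ from the inside of $\psi(\gamma')$ to the inside of $\psi(\gamma)$, and its critical points lie in $K_\psi$. Choose an ordinary (holomorphic) polynomial $p$ such that
$$p(x)=0\ \text{ and }\ p'(x)=1/\nu(x)\quad\text{for }x\in\psi(Z),$$
and such that $p(f^k(c))=0$ for every critical point $c$ and $1\le k\le n$. These conditions are consistent even if several tips have the same image, or a critical orbit meets $\psi(Z)$. Put
$$h(z)=z+\varepsilon p(z),\qquad F=h\circ f,\qquad\kappa=\psi^{-1}\circ h\circ\psi.$$
Thus in the external coordinate $F$ reads $\kappa\circ E$.

\begin{lemma}\label{opening}
(i) As $\varepsilon\to0$, $\kappa$ tends to the identity locally uniformly on $\D\setminus\{0\}$, and in each chart
$$\kappa(w)=(1-\varepsilon)w+o(1)\quad\text{uniformly on }\Lambda_{R_1}\cap\{|w|\le4/\varepsilon\}.$$

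(ii) There is $\delta>0$ such that, for all small $\varepsilon$, the flat $2\delta$-neighbourhood of $\kappa(\ov Q\cap\ov A)$ lies in $Q'\setminus\{0\}$.

(iii) For small $\varepsilon$, $F$ is polynomial-like of degree $d$ from $V'=\Ch\setminus\psi(\ov{Q'})$ onto the inside of $\psi(\kappa(\partial Q))$. Its critical points $c$ satisfy $F^k(c)\in V'$ for $0\le k\le n$.
\end{lemma}

\begin{proof}
The first assertion of (i) is clear. Near $x=\psi(t)$, the map $h$ increases $\log(z-x)$ by $\varepsilon(1+o(1))/\nu(x)$, where $o(1)\to0$ as $z\to x$ and $\varepsilon\to0$. Comparing with Lemma \ref{petal}(iii), the factor $\nu(x)$ cancels and we obtain
$$\kappa(w)=w-\varepsilon w(1+o(1))\qquad\text{as }w\to\infty,\ \varepsilon\to0.$$
This proves (i) for $\varepsilon^{-1/2}\le|w|\le4/\varepsilon$. For smaller $|w|$ it suffices to note that $\kappa(w)-w=O(\varepsilon|w|)$.

Away from the tips, (ii) follows from $\ov\Pi\setminus Z\subset\Pi'$. In a chart, the sector $\{|\arg w|\le3\pi/4\}$ is preserved by $w\mapsto(1-\varepsilon)w$, and it lies at distance $1/\sqrt2$ from the straight sides of $Q'$. The circular end of $Q'$ lies in $\{|w|\ge3/\varepsilon-1\}$, whereas $|\kappa(w)|\le3/\varepsilon-3+o(1)$ on $\ov Q$. This proves (ii).

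The map $f$ is proper of degree $d$ from $V'$ onto the inside of $\psi(\partial Q)$. For small $\varepsilon$, $h$ is univalent on a fixed disc containing this curve. By (ii) the curve $\kappa(\partial Q)$ lies in $Q'$, and it surrounds $0$, so the inside of its image under $\psi$ contains $\ov{V'}$. Finally $F$ and $f$ have the same critical points in $V'$, and by the choice of $p$ we have $F^k(c)=f^k(c)\in K_\psi$ for $k\le n$.
\end{proof}

The leading term of $\kappa$ does not depend on $\psi$. To exploit this, take two maps $\psi_0,\psi_1\in\M(E)$ and carry out the construction for both, with the same $n$ and $\varepsilon$. We distinguish the resulting objects by subscripts.

\begin{lemma}\label{compare}
For small $\varepsilon$ there is a quasiconformal homeomorphism $\tau$ of $\ov{Q'}$, equal to the identity near $0$ and near $\partial Q'$, such that $\tau\circ\kappa_0=\kappa_1$ on $\partial Q$. As $\varepsilon\to0$, $\tau$ tends to the identity and its dilatation tends to $1$.
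\end{lemma}

\begin{proof}
By Lemma \ref{opening}, after decreasing $\delta$ if necessary, the holomorphic map $\sigma=\kappa_1\circ\kappa_0^{-1}$ is defined on the flat $\delta$-neighbourhood of $\kappa_0(\partial Q)$, and it moves points there a flat distance $o(1)$. Let $\chi$ be a function with values in $[0,1]$ which equals $1$ on $\kappa_0(\partial Q)$, vanishes outside its $\delta/2$-neighbourhood, and is $(2/\delta)$-Lipschitz for the flat metric. In the coordinate $z$ of $\D$ put
$$\tau(z)=z+\chi(z)\,(\sigma(z)-z),$$
and extend $\tau$ by the identity to $\C$. By Koebe's distortion theorem, the density of the flat metric varies by a bounded factor on the flat $\delta$-balls centred on $\kappa_0(\partial Q)$. Hence $|\nabla\chi|\,|\sigma(z)-z|$ tends to zero uniformly, and by Cauchy's estimate so does $\sigma'-1$ on the support of $\chi$. The Lipschitz constant of $\tau-\mathrm{id}$ therefore tends to zero. So $\tau$ is a homeomorphism, supported in $Q'\setminus\{0\}$, with the stated properties.
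\end{proof}

\section{The locus $\M(E)$ is connected}\label{conn}
\subsection{Joining the opened maps}
We keep the notation of Section \ref{open}, with $\varepsilon$ small.

\begin{prop}\label{join}
There is a compact connected set $\Y$ of normalised conformal embeddings of $Q'$ with the following properties.

(i) $\Y$ contains $\psi_0|_{Q'}$, and a map $\Xi\circ\psi_1\circ\tau$, where $\Xi$ is a quasiconformal homeomorphism of $\Ch$ whose dilatation is at most that of $\tau$.

(ii) For every $\omega\in\Y$, the map $\omega\circ\kappa_0\circ E\circ\omega^{-1}$ extends from $\omega(Q'\cap A')$ to a holomorphic map $g$ on the inside of $\omega(\gamma')$. Every critical point $c$ of $g$ satisfies $g^k(c)\notin\omega(Q')$ for $0\le k\le n$.
\end{prop}

\begin{proof}
We first choose a {\it tubing} in the sense of \cite{DH2}: a quasiconformal homeomorphism
$$T_0:\ov{Q'}\to\{|z|\ge2\}\cup\{\infty\}$$
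with $T_0(0)=\infty$ and $T_0\circ\kappa_0\circ E=m_d\circ T_0$ on $\partial Q'$. To obtain one, map $\kappa_0(\partial Q)$ piecewise smoothly onto $\{|z|=2^d\}$, lift this map to $\partial Q'$, and interpolate. By Lemma \ref{compare}, $T_1=T_0\circ\tau^{-1}$ satisfies the same relation with $\kappa_1$ in place of $\kappa_0$.

We use $T_i$ to straighten $F_i$, for $i=0,1$. Extend $F_i|_{V_i'}$ to the sphere by $\psi_i\circ T_i^{-1}\circ m_d\circ T_i\circ\psi_i^{-1}$. Take the form $(T_i\circ\psi_i^{-1})^*\mu_0$ on $\psi_i(Q')$, pull it back into $V_i'$ by the iterates of $F_i$, and use $\mu_0$ on the points which never leave $V'_i$. The resulting form is invariant and has bounded dilatation. Integrate it by a map $\Theta_i$ for which $\Theta_i\circ\psi_i\circ T_i^{-1}(z)=z+O(1/z)$. Then $\Theta_i$ conjugates the extended map to a monic centred polynomial $P_i$, and
$$\Theta_i\circ\psi_i=\beta_{P_i}\circ T_i\quad\text{on }\ov{Q'}.$$
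Thus $\Theta_i(V_i')=\{G_{P_i}<\log2\}$, and Lemma \ref{opening}(iii) shows that $P_i\in\mathcal P(d^{-n}\log2)$.

By Proposition \ref{poly} there is a path in $\mathcal P(d^{-n}\log2)$ from $P_0$ to $P_1$. Let $X$ be its image. We apply Lemma \ref{transfer} with $\Omega=Q'$ and
$$e_P=\beta_P\circ T_0,\qquad W_P=\{G_P<\log2\},\qquad f_P=P.$$
Pulling $(e_P)_*\mu_0$ back by the iterates of $P$ shows that every $P\in X$ belongs to an admissible pair, provided that $L$ is at least the dilatation of $T_0$. Let $\Y$ be the set of maps $\omega=\Phi\circ e_P$. It is compact and connected.

To prove (i), take the form $(\psi_1\circ\tau)_*\mu_0$ on $\psi_1(Q')$ and spread it into $V_1'$ by $F_1$ as before. Integrate it by a map $\Xi$ for which $\Xi\circ\psi_1\circ\tau$ is normalised. If $L$ has been chosen large enough, the pairs $(P_0,\Theta_0^{-1})$ and $(P_1,\Xi\circ\Theta_1^{-1})$ are admissible. The first gives $\omega=\psi_0$, and the second gives
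$$\omega=\Xi\circ\Theta_1^{-1}\circ\beta_{P_1}\circ T_1\circ\tau=\Xi\circ\psi_1\circ\tau.$$

To prove (ii), let $(P,\Phi)$ be admissible and put $g=\Phi\circ P\circ\Phi^{-1}$ on $\Ch\setminus\omega(Q')$. On $\partial Q'$ we have
$$g\circ\omega=\Phi\circ\beta_P\circ m_d\circ T_0=\omega\circ\kappa_0\circ E.$$
By Lemma \ref{opening}(ii) the right-hand side is defined and finite on $Q'\cap\ov{A'}$. The two definitions of $g$ agree along $\omega(\partial Q')$, which is a quasicircle and hence removable. So $g$ is holomorphic on the inside of $\omega(\gamma')$. It is proper of degree $d$ there, and therefore has $d-1$ critical points, counted with multiplicity. These must be the images under $\Phi$ of the critical points of $P$, whose first $n$ iterates lie in $W_P$ because $M(P)<d^{-n}\log2$.
\end{proof}

\subsection{Closing the petals}
The dilatation of the tubing is not controlled as $\varepsilon\to0$. This does not matter, since we take limits only of the univalent maps $\omega$ and the holomorphic maps $g$.

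For each $n$, choose $\varepsilon=\varepsilon_n<1/n$ so small that Proposition \ref{join} applies, that $\kappa_0$ is within $1/n$ of the identity on $\{1/n\le|z|\le1-1/n\}$, and that $\tau$ is within $1/n$ of the identity and has dilatation less than $1+1/n$. Write $Q'_n$ and $\Y_n$ for the resulting domain and set of embeddings.

\begin{prop}\label{limit}
Let $\omega_n\in\Y_n$ converge, along a subsequence and locally uniformly on $\Pi'$, to $\psi$. Then $\psi$ extends to an element of $\M(E)$.
\end{prop}

\begin{proof}
The limit $\psi$ is a normalised conformal embedding of $\Pi'$. The maps $g_n$ of Proposition \ref{join}(ii) converge to $\psi\circ E\circ\psi^{-1}$ locally uniformly on $\psi(\Pi'\cap A')$. By the maximum principle they converge on the whole inside of $\psi(\gamma')$ to a holomorphic map $f$. This map is proper of degree $d$ onto the inside of $\psi(\gamma)$.

Each critical point $c$ of $f$ is a limit of critical points of the $g_n$, and each compact subset of $\psi(\Pi')$ lies in $\omega_n(Q_n')$ for large $n$. It follows by induction on $k$ that
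\begin{equation}\label{never}
f^k(c)\text{ is defined and lies outside }\psi(\Pi')\text{, for every }k\ge0.
\end{equation}

Put $\Pi_1=\Pi'$ and $\Pi_{k+1}=\Pi'\cup E^{-1}(\Pi_k\cap A)$. Since $E:A'\to A$ is a covering of annuli, these sets are simply connected domains. They increase, and by Definition \ref{ext}(2) their union is $\D$. Suppose that $\psi$ has been extended univalently to $\Pi_k$, with $f\circ\psi=\psi\circ E$ on $\Pi_k\cap A'$. Every point of $\psi(\Pi_k)$ lies in $\psi(\Pi')$ or reaches it under $f$. So by (\ref{never}) the annulus $\psi(\Pi_k\cap A)$ contains no critical value. Its preimage under $f$ is thus an annulus adjacent to $\psi(\gamma')$, which covers it $d$ times. We can therefore lift $\psi$, through the coverings $E$ and $f$, to a conformal isomorphism
$$\Pi_{k+1}\cap A'=E^{-1}(\Pi_k\cap A)\longrightarrow f^{-1}(\psi(\Pi_k\cap A))$$
which agrees with $\psi$ near $\gamma'$. By the identity theorem it agrees with $\psi$ on $\Pi_k\cap A'$. Its image is inside $\psi(\gamma')$, whereas $\psi$ maps the inside of $\gamma'$ to the outside of $\psi(\gamma')$. So we have extended $\psi$ univalently to $\Pi_{k+1}$.

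By induction $\psi$ extends to an element of $\Sigma$ with $f\circ\psi=\psi\circ E$ on $A'$. By Lemma \ref{petal}(i), $\psi\in\M(E)$.
\end{proof}

\subsection{Completing the proof of the Main Theorem}\label{final}
Suppose first that $E$ has petals. Then $\M(E)$ is compact by Lemma \ref{petal}. Let $\psi_0,\psi_1\in\M(E)$, and form the sets $\Y_n$. Restrict all our embeddings to a fixed small disc about $0$. The $\Y_n$ become continua in the compact metric space of normalised univalent maps on that disc, and restriction embeds $\M(E)$ in the same space. After passing to a subsequence, the $\Y_n$ converge in the Hausdorff metric to a continuum $\Y_\infty$. Any sequence $\omega_n\in\Y_n$ is normal on $\Pi'$, so $\Y_\infty\subset\M(E)$ by Proposition \ref{limit}.

Every $\Y_n$ contains $\psi_0$. It also contains a map $\Xi_n\circ\psi_1\circ\tau_n$, where $\tau_n\to\mathrm{id}$ and the dilatation of $\Xi_n$ tends to $1$. As in Lemma \ref{transfer}, the normalisation makes the sequence $\Xi_n$ precompact. Any limit is an affine map $\Xi$ for which $\Xi\circ\psi_1$ is normalised, and so it is the identity. Hence $\psi_1\in\Y_\infty$. Any two points of $\M(E)$ thus lie in a connected subset, and $\M(E)$ is connected.

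If $E$ has cusps, we apply this conclusion to the map $\widehat E$ of Proposition \ref{cusp}, and the theorem follows from Proposition \ref{reduce}.\qed

\section{Proof of the Corollary to the Main Theorem}\label{cor}
(i) For $\psi\in\M(B_d)$, the map $\psi\circ B_d\circ\psi^{-1}$ is defined on all of $\psi(\D)$, and by Lemma \ref{petal}(i) it extends to a rational map $R$ of degree $d$ which depends continuously on $\psi$. The domain $\psi(\D)$ is completely invariant by (\ref{inv}). By the proof of Lemma \ref{petal}(iii), it lies in the basin of an invariant attracting direction at the parabolic fixed point and contains a petal for that direction. So it is the whole of this basin, and $R\in\mathcal B_d$.

Conversely, every $R\in\mathcal B_d$ is conformally conjugate to $B_d$ on its basin (see \cite[Section 2]{BLLM}). After a M\"obius change of coordinate the conjugacy is normalised, and it then lies in $\M(B_d)$ by Lemma \ref{petal}(i). Hence $\mathcal B_d/PSL(2,\C)$ is a continuous image of $\M(B_d)$.

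(ii), (iii) We saw in Section \ref{examples} that these are parabolic external maps with cusps. It remains to check that Definition \ref{locus} describes the matings of the Introduction. If $\psi$ satisfies Definition \ref{locus}, then $f_\psi$, extended by $\psi\circ E\circ\psi^{-1}$ to $\Ch\setminus\psi(\Delta)$, is such a mating by (\ref{inv}).

Conversely, let $f$ be a mating with normalised conjugacy $\psi$. By hypothesis $\psi$ has a limit along each side of $\Delta$ at each tip. It also has a limit along the preimages of these sides at the points of $Z'\setminus Z$. Indeed, the cluster set along such an arc is connected, and it lies in a fibre of $f$ within $K$. This fibre is countable, since $f$ is meromorphic and nowhere locally constant near $K\setminus\psi(Z)$. By Lindel\"of's theorem $\psi$ has a non-tangential limit at each point of $Z'$. As $\Pi'$ approaches $\Sone$ non-tangentially, $\psi$ extends continuously to $\ov{\Pi'}$. Finally $f$ maps $\Ch\setminus\psi(\Pi')$ into $\Ch\setminus\psi(\Pi)\subset\C$. So $\psi$ satisfies Definition \ref{locus}, and the Main Theorem applies.\qed

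\appendix
\section{Appendix: Polynomials with slowly escaping critical points}
We prove Proposition \ref{poly}, using the stretching deformation of Branner and Hubbard \cite{BH}. We need only its tangent vector at each parameter, and no continuity of stretching in the parameter is required.

Parametrise monic centred polynomials $q$ by their critical points $c_1,\dots,c_{d-1}$, with $\sum c_i=0$, and by $q(0)$. The parameter $\lambda$ ranges over a vector space $\C^{d-1}$. Put $P_\lambda=q$, or $P_\lambda=\bar q$ in the anti-holomorphic case. The functions $G_i(\lambda)=G_{P_\lambda}(c_i)$ are continuous, and real analytic where they are positive. (In the anti-holomorphic case, apply the usual statement to the second iterate, which has the same Green function.) The function $M=\max_iG_i$ is proper. Indeed $\beta_P$ is univalent on $\{\log|z|>M\}$, so by the area theorem the critical points and critical values lie in $\{|z|\le2e^{dM}\}$.

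Let $M(\lambda)>0$, and write $P=P_\lambda$. For real $s$ the map $z\mapsto z|z|^{e^s-1}$ commutes with $m_d$. Carry its Beltrami form to a neighbourhood of $\infty$ by $\beta_P$, spread it by the dynamics, and use $\mu_0$ on the filled Julia set. The result is $\tanh(s/2)$ times a fixed invariant form. For small $s$, integrate it by a map $H_s$ near the identity, normalised so that $P_s=H_s\circ P\circ H_s^{-1}$ is monic and centred. By \cite{AB}, the map $P_s$ and its critical points $H_s(c_i)$ trace a smooth path through $\lambda$. Moreover $G_{P_s}\circ H_s=e^sG_P$.

A negative multiple $v$ of the tangent vector to this path therefore satisfies $dG_i(v)<-1$ at $\lambda$, for every $i$ with $G_i(\lambda)>0$. These inequalities persist near $\lambda$, and near $\lambda$ only these indices can realise the maximum $M$. The inequalities are convex in $v$. So a partition of unity produces a smooth vector field $\xi$ on $\{M>0\}$ such that
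$$dG_i(\xi)\le-1\quad\text{wherever }G_i=M.$$
Multiply $\xi$ by a smooth non-negative function which vanishes near $\{M=0\}$ and equals $1$ on $\{M\ge a/2\}$. Along the resulting flow $M$ does not increase, and it decreases at rate at least $1$ while $M\ge a/2$. As $M$ is proper, the flow exists for all positive time.

Given two parameters in $\{M<a\}$, join them by a segment in $\C^{d-1}$. After a finite time the flow has carried the whole segment into $\{M<a\}$, and the trajectories of its endpoints have never left this set. Hence $\{M<a\}$ is path connected, and so is its image $\mathcal P(a)$.\qed

\end{document}
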